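\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,parskip,enumerate}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Unit}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bG}{\overline{\mathcal{G}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\Uev}{U_{\mathrm{ev}}}
\newcommand{\eps}{\epsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
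\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Rems}[Theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Partial locally compact quantum groups and\\ non-compact real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct operator algebraic quantizations, with invariant weights, of non-compact real simple Lie groups of arbitrary rank. For every real form of Hermitian type, such as $\mathfrak{su}(m,n)$ or $\mathfrak{sp}(2n,\R)$, and every $0<q<1$, we obtain a locally compact quantum groupoid with a finite object set. Its unitary representations differentiate, compatibly with tensor products, to $^*$-representations of the quantized enveloping algebra of the real form. For $\so(2n,1)$ we obtain a genuine locally compact quantum group, which for $n=1$ is the extended quantum $SU(1,1)$ group of Koelink and Kustermans.
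\end{abstract}

\section*{Introduction}

For real $q$, each real simple Lie algebra with a compact Cartan subalgebra has a quantized enveloping Hopf $^*$-algebra. It is an old problem to integrate these to \emph{locally compact quantum groups} \cite{KV}. Compact groups are well understood, as are complex groups regarded as real groups \cite{PW}. But Woronowicz \cite{Wor} showed that already for $SU(1,1)$ the comultiplication does not exist on the level of Hilbert space operators. Following a proposal of Korogodsky \cite{Kor}, Koelink and Kustermans \cite{KK} overcame this by passing to a $\mathbb{Z}_2$-extension, see also \cite{GKK}. To our knowledge, no such construction was known beyond $\mathfrak{sl}_2$. In higher rank there is a large algebraic theory \cite{Vak}. There is also a different quantization by coideals (see \cite{DCDT}), which does not provide a comultiplication.

In \cite{DC5}, De Commer introduced \emph{C$^*$-algebraic partial compact quantum groups}, which are quantum groupoids with a classical but non-central object set. He found that the representations of the function algebra on dynamical quantum $SU(2)$ are governed by $U_q(\mathfrak{su}(1,1))$. We will show that a non-compact version of his notion solves the integration problem for a large class of real forms in every rank.

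Let $\g_\R$ be of Hermitian type, with Weyl group $W$ and compact Weyl group $W_c$. We construct a \emph{partial locally compact quantum group} with object set $W/W_c$, the set which classically labels the open orbits on the flag manifold. It has a von Neumann algebra, a comultiplication, and a weight which is both left and right invariant. Each of its unitary representations carries densely defined $^*$-representations of $U_q(\g_\R)$ and of its Galois objects. These are compatible with tensor products, and faithful for a suitable representation. For $\g_\R=\so(2n,1)$ the same holds with a single object, so that we obtain a locally compact quantum group. The precise statement is Theorem \ref{TheoMain}, and its limits are discussed in Remarks \ref{RemsEnd}.

The strategy goes back to De Commer, who showed that an action on a type I factor produces a new quantum group \cite{DC1,DC3}, and recovered in this way the group of Koelink and Kustermans \cite{DC2}. Enock \cite{En2} extended the underlying Galois theory to measured quantum groupoids. The twisted enveloping algebras which we use, and the ergodic actions attached to their highest weight modules, come from \cite{DC4}. Closely related are \cite{DCM} and, for the role of signatures in type A, \cite{DCMo}. What we add is a determination in all types of the von Neumann algebras of these actions, a direct construction of the invariant weight, and a differentiation procedure valid in any rank. The last is modelled on the decoupling method of \cite[Section 6]{DC5}.

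The paper is organized as follows. The \emph{first section} contains the definitions. In the \emph{second section}, we attach a partial locally compact quantum group to an ergodic action on a finite sum of type I factors. In the \emph{third section}, we construct such actions of $q$-deformed compact Lie groups. In the \emph{fourth section}, we differentiate representations and prove the main theorem.

\section{Partial locally compact quantum groups}

Tensor products of von Neumann algebras are spatial, and we use the leg numbering notation. We abbreviate `normal semifinite faithful' to nsf.

\begin{Def}\label{DefPlc} Let $X$ be a finite set. A (unimodular) \emph{$X$-partial locally compact quantum group} $\HH$ consists of
\begin{itemize}
\item a von Neumann algebra $M$ with an nsf weight $\phi$,
\item non-zero orthogonal projections $\Unit_{xy}\in M$, for $x,y\in X$, with sum $1$, and
\item a normal injective $^*$-homomorphism $\Delta:M\to M\otimes M$, not necessarily unital.
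\end{itemize}
With $\lambda_x=\sum_y\Unit_{xy}$ and $\rho_y=\sum_x\Unit_{xy}$, we require the following.
\begin{enumerate}
\item[(U)] $\Delta(\Unit_{xz})=\sum_y\Unit_{xy}\otimes\Unit_{yz}$.
\item[(C)] $(\Delta\otimes\id)\Delta=(\id\otimes\Delta)\Delta$.
\item[(I1)] The $\Unit_{xy}$ lie in the centralizer of $\phi$.
\item[(I2)] For $m\in M^+$ with $\phi(m)<\infty$,
\[(\id\otimes\phi)\Delta(m)=\sum_x\phi(\lambda_xm\lambda_x)\lambda_x,\qquad(\phi\otimes\id)\Delta(m)=\sum_y\phi(\rho_ym\rho_y)\rho_y.\]
\end{enumerate}
\end{Def}

\begin{Rem} For $|X|=1$ this is a unimodular locally compact quantum group \cite{KV}. In general it is a measured quantum groupoid \cite{Les,En1} with base $\C^X$, the invariant operator valued weights being the right hand sides in (I2). The invariant integrals of \cite{DC5} satisfy the same identities, but with $\phi(\Unit_{xy})=1$. In our examples $\phi(\Unit_{xy})=\infty$.
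\end{Rem}

\begin{Def}\label{DefRep} A \emph{unitary representation} of $\HH$ is a Hilbert space $\cE=\bigoplus_{x,y}\cE_{xy}$, with projections $p_{xy}$ onto the components, and an element $\cV\in B(\cE)\otimes M$ such that
\begin{enumerate}
\item[(Co1)] $(\id\otimes\Delta)\cV=\cV_{12}\cV_{13}$,
\item[(Co2)] $(1\otimes\Unit_{xx'})\cV(1\otimes\Unit_{yy'})=(p_{xy}\otimes1)\cV(p_{x'y'}\otimes1)$,
\item[(Co3)] $\cV^*\cV=\sum_{x,y}p_{xy}\otimes\rho_y$ and $\cV\cV^*=\sum_{x,y}p_{xy}\otimes\lambda_x$.
\end{enumerate}
Intertwiners are required to preserve the grading. The \emph{tensor product} of $\cV$ and $\cV'$ is $\cV_{13}\cV'_{23}$, on the space with components $\bigoplus_y\cE_{xy}\otimes\cE'_{yz}$.
\end{Def}

\section{Construction from an ergodic action}\label{SecGen}

Let $\mathbb{G}$ be a compact quantum group with Haar state $h$, and let $A=L^\infty(\mathbb{G})$ act on $L^2=L^2(\mathbb{G})$. Let $H=\bigoplus_{x\in X}H_x$ be a finite sum of non-zero separable Hilbert spaces, with projections $p_x$. Fix an ergodic action
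\[\alpha:B\to B\otimes A,\qquad B=\bigoplus_{x\in X}B(H_x).\]
Its invariant state $\varphi=(\id\otimes h)\alpha$ is faithful, and we write $\varphi=\Tr_D=\Tr(D\,\cdot\,)$. We assume that the modular groups satisfy
\begin{equation}\label{EqMod}(\id\otimes\sigma^h_t)\circ\alpha=(\sigma_t^\varphi\otimes\id)\circ\alpha\circ\sigma^\varphi_t.\end{equation}
Fix an orthonormal basis $\{e_k\}$ of $H$, adapted to the $H_x$, with $De_k=d_ke_k$. The matrix units are written $e_{jk}$.

On $H_x\otimes L^2$, the algebra $\alpha(B)$ commutes with $1\otimes A'$. So there are normal $A'$-modules $\cL_{xy}$ and $A'$-linear unitaries
\[\bigoplus_yH_y\otimes\cL_{xy}\to H_x\otimes L^2\]
carrying $b\otimes1$ to $\alpha(b)$. Put $\cL=\bigoplus\cL_{xy}$, and let $\cQ$ be the commutant of $A'$ on $L^2\oplus\cL$. One corner of $\cQ$ is $A$. Let $M\subseteq B(\cL)$ be the other corner, and $\Unit_{xy}\in M$ the projection onto $\cL_{xy}$.

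\begin{Theorem}\label{TheoRefl} There are $\Delta$ and $\phi$ making $(M,\{\Unit_{xy}\})$ into an $X$-partial locally compact quantum group $\HH$, with $\phi(\Unit_{xy})=\Tr(D^{-1}p_x)$.
\end{Theorem}

The proof will take three lemmas. The above unitaries combine to a partial isometry $\cG=\sum e_{jk}\otimes g_{jk}\in B(H)\otimes\cQ$, with $g_{jk}:\cL\to L^2$, such that for $b\in B$
\begin{equation}\label{EqG}\cG(b\otimes1)\cG^*=\alpha(b),\qquad\cG^*(p_x\otimes1)\cG=\sum_yp_y\otimes\Unit_{xy}.\end{equation}
Moreover $(p_x\otimes1)\cG=\cG(1\otimes\lambda_x)$ and $\cG(p_y\otimes1)=\cG(1\otimes\rho_y)$. In particular, $g_{jk}g_{j'k'}^*$ is the $(j,j')$-entry of $\alpha(e_{kk'})$ if $e_{kk'}\in B$, and is zero otherwise. The vectors $g_{jk}^*\xi$ with $\xi\in L^2$ are total in $\cL$. Write $\Pi=\cG^*\cG=\sum_yp_y\otimes\rho_y$.

\begin{Lem}\label{LemCom} The comultiplication of $A$ extends to a normal injective $^*$-homomorphism $\Delta:\cQ\to\cQ\otimes\cQ$ with $(\id\otimes\Delta)\cG=\cG_{12}\cG_{13}$. Its restriction to $M$ satisfies (U) and (C).
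\end{Lem}

\begin{proof} Let $\tilde g_{jk}$ be the entries of $\cG_{12}\cG_{13}$. By \eqref{EqG} and the coaction identity,
\[\tilde g_{jk}\tilde g_{j'k'}^*=\Delta(g_{jk}g_{j'k'}^*).\]
Choose one basis vector $e_{k(y)}$ in each $H_y$. The column $\mathbf g=(g_{j,k(y)})_{j,y}$ satisfies $\mathbf g^*\mathbf g=1_M$, so it identifies $\cQ$ with a corner of $B(\ell^2)\otimes A$. The corresponding column $\tilde{\mathbf g}$ is a partial isometry with range projection $(\id\otimes\Delta)(\mathbf g\mathbf g^*)$. Hence
\[\Delta(n)=(\id\otimes\Delta)(n\mathbf g^*)\tilde{\mathbf g},\qquad\Delta(m)=\tilde{\mathbf g}^*(\id\otimes\Delta)(\mathbf gm\mathbf g^*)\tilde{\mathbf g},\]
for $n\in1_A\cQ1_M$ and $m\in M$, define a normal injective extension. We have $\Delta(g_{jk})=\tilde g_{jk}\tilde{\mathbf g}^*\tilde{\mathbf g}$ and $\Delta(g_{jk})\Delta(g_{jk})^*=\tilde g_{jk}\tilde g_{jk}^*$, so $\Delta(g_{jk})=\tilde g_{jk}$.

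Coassociativity holds on $A$ and on the $g_{jk}$, which generate $\cQ$. Applying $\id\otimes\Delta$ to the second identity in \eqref{EqG} gives (U).
\end{proof}

Identify $L^2(B)$ with $\bigoplus_yH_y\otimes\bar H_y$ by $e_{jk}\Omega=d_k^{1/2}e_j\otimes\bar e_k$, where $\Omega$ is the cyclic vector. The commutant of $B$ is then $\bar B=\bigoplus_yB(\bar H_y)$. We use the symbols $D$ and $p_x$ on $\bar H$ as well. Let $\cU_B$ be the unitary representation of $\mathbb{G}$ on $L^2(B)$, given by $\cU_B(b\Omega\otimes\xi)=\alpha(b)(\Omega\otimes\xi)$.

\begin{Lem}\label{LemConj} There is a partial isometry $\bG\in B(\bar H)\otimes\cQ$ with entries $\bar g_{jk}=(d_j/d_k)^{1/2}g_{jk}^*$. It maps $\bar H_y\otimes L^2$ unitarily onto $\bigoplus_x\bar H_x\otimes\cL_{xy}$, and
\[\cU_B=\cG_{13}\bG_{23},\qquad(\id\otimes\Delta)\bG=\bG_{12}\bG_{13}.\]
\end{Lem}

\begin{proof} The operator $\cG_{13}^*\cU_B$ is a unitary from $\bigoplus_yH_y\otimes\bar H_y\otimes L^2$ onto $\bigoplus_{x,y}H_y\otimes\bar H_x\otimes\cL_{xy}$. It commutes with $B$ and $A'$, so it is of the form $\bG_{23}$. The entries are read off from
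\[\cU_B(e_{kk'}\Omega\otimes\xi)=\sum_{j,j'}e_{jj'}\Omega\otimes g_{jk}g_{j'k'}^*\xi.\]
The last identity then follows entrywise from Lemma \ref{LemCom}.
\end{proof}

Write $\bar\Pi=\bG\,\bG^*=\sum_xp_x\otimes\lambda_x$.

\begin{Lem}\label{LemWeight} There is an nsf weight $\phi$ on $M$ satisfying (I1) such that, for all positive $Z$ in $B(H)\otimes M$, resp.\ $B(\bar H)\otimes M$,
\begin{align}(\Tr_{D^{-1}}\otimes h)(\cG Z\cG^*)&=(\Tr_D\otimes\phi)(\Pi Z\Pi),\label{EqW1}\\
(\Tr_{D^{-1}}\otimes h)(\bG^*Z\bG)&=(\Tr_D\otimes\phi)(\bar\Pi Z\bar\Pi).\label{EqW2}\end{align}
\end{Lem}

\begin{proof} By \eqref{EqMod}, $\sigma_t^h$ multiplies $g_{jk}g_{j'k'}^*$ by $(d_jd_k/d_{j'}d_{k'})^{it}$. So, with $\nabla_h$ the modular operator of $h$,
\[\nabla^{it}g_{jk}^*\xi=(d_jd_k)^{-it}g_{jk}^*\nabla_h^{it}\xi\]
defines a one-parameter unitary group on $\cL$. It commutes with the $\Unit_{xy}$, and implements on $A'$ the same automorphisms as $\nabla_h^{it}$.

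By Connes' characterization of spatial derivatives \cite{Con}, there is then an nsf weight $\phi$ on $M$ with $d\phi/dh'=\nabla$, where $h'$ is the state on $A'$ opposite to $h$. The modular group of $h\oplus\phi$ on $\cQ$ is implemented by $\nabla_h^{it}\oplus\nabla^{it}$. Thus (I1) holds, and $\sigma_t(g_{jk})=(d_jd_k)^{it}g_{jk}$.

It follows that $\cG$ and $\bG$ lie in the centralizer of $(\Tr_{D^{-1}}\otimes h)\oplus(\Tr_D\otimes\phi)$. As they are partial isometries, we get \eqref{EqW1} and \eqref{EqW2}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{TheoRefl})] Taking $Z=e_{kk}\otimes\lambda_x$ with $e_k\in H_y$ in \eqref{EqW1} gives $\phi(\Unit_{xy})=\Tr(D^{-1}p_x)$. In particular $\Unit_{xy}\neq0$. It remains to prove (I2).

Fix $m\in M^+$ with $\phi(m)<\infty$. View $n=(\phi\otimes\id)\Delta(m)$, an element of the extended positive part of $M$, as a closed quadratic form on $\cL$. Put $n_0=\sum_y\phi(\rho_ym\rho_y)\rho_y$. For a finite sum $\eta=\sum\eta_ke_k$, let $b=|\eta\rangle\langle\eta|$ and $Y=\cG(b\otimes m)\cG^*$. Then
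\[(\id\otimes\Delta)Y=\cG_{12}Z\cG_{12}^*,\qquad Z=\cG_{13}(b\otimes\Delta(m))\cG_{13}^*.\]
Since $\Pi_{12}\cG_{13}=\cG_{13}\Delta(1_M)_{23}$, we have $\Pi_{12}Z\Pi_{12}=Z$. Apply $\Tr_{D^{-1}}\otimes h\otimes\omega_\xi$, with $\omega_\xi$ the vector functional of $\xi\in L^2$. Using the invariance of $h$, and \eqref{EqW1} on both sides, we find
\[\|\xi\|^2\sum_y\Tr_D(p_ybp_y)\,\phi(\rho_ym\rho_y)=\sum_jd_j\;n\Big[\sum_k\bar\eta_kg_{jk}^*\xi\Big].\]
With $\zeta=\sum d_k^{1/2}\bar\eta_k\bar e_k$, Lemma \ref{LemConj} turns this into
\[(1\otimes n_0)\big[\bG(\zeta\otimes\xi)\big]=(1\otimes n)\big[\bG(\zeta\otimes\xi)\big].\]
By polarization, the two forms agree on a dense subspace of the range of $\bar\Pi$. As one is bounded and the other closed, they agree on the whole range. So $n=n_0$ on each $\lambda_x\cL$. Finally, (I1) and the identity $\Delta(m)(\rho_x\otimes1)=\Delta(m)(1\otimes\lambda_x)$ give $n[\xi]=\sum_xn[\lambda_x\xi]$ for $\xi\in\cL$. Hence $n=n_0$.

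For left invariance, put $n=(\id\otimes\phi)\Delta(m)$ and $n_0=\sum_x\phi(\lambda_xm\lambda_x)\lambda_x$. Take $b=|\bar\eta\rangle\langle\bar\eta|$ and $Y=\bG^*(b\otimes m)\bG$, so that
\[(\id\otimes\Delta)Y=\bG_{13}^*\bG_{12}^*(b\otimes\Delta(m))\bG_{12}\bG_{13},\qquad\bG_{12}\bar\Pi_{13}=\Delta(1_M)_{23}\bG_{12}.\]
Apply $\Tr_{D^{-1}}\otimes\omega_\xi\otimes h$ and use \eqref{EqW2}. This shows that $1\otimes n$ and $1\otimes n_0$ agree on the vectors $\cG^*(\zeta\otimes\xi)$ with $\zeta=\sum d_j^{1/2}\eta_je_j$. We conclude as before, with $\Pi$ and the $\rho_y$ in place of $\bar\Pi$ and the $\lambda_x$.
\end{proof}

The representations of $\HH$ can be described in terms of $\alpha$ alone. For $c\in\bar B$, put
\[\bar\alpha(c)=\cU_B^*(c\otimes1)\cU_B=\bG^*(c\otimes1)\bG\in\bar B\otimes A.\]

\begin{Def}[\cite{DCDR}] An \emph{equivariant correspondence} is a Hilbert space $\cK$ with commuting normal unital representations of $B$ and $\bar B$ and a unitary representation $\cU$ of $\mathbb{G}$, such that
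\[\cU(b\otimes1)=\alpha(b)\cU,\qquad(c\otimes1)\cU=\cU\bar\alpha(c),\qquad b\in B,\ c\in\bar B.\]
\end{Def}

\begin{Prop}\label{PropEquiv} The unitary representations of $\HH$ form a category equivalent to that of the equivariant correspondences, by
\[\cK=\bigoplus_{x,y}H_x\otimes\cE_{xy}\otimes\bar H_y,\qquad\cU=\cG_{14}\cV_{24}\bG_{34}.\]
\end{Prop}

\begin{proof} Conditions (Co2) and (Co3) say that, for all $x'$ and $y$, the operator $\cV$ restricts to a unitary
\begin{equation}\label{EqVmap}\bigoplus_{y'}\cE_{x'y'}\otimes\cL_{yy'}\to\bigoplus_x\cE_{xy}\otimes\cL_{xx'},\end{equation}
and vanishes on the complement of these spaces. So $\cU$ is a unitary on $\cK\otimes L^2$. It is a representation by (Co1) and Lemmas \ref{LemCom} and \ref{LemConj}. The two covariance relations are inherited from $\cG$ and $\bG$.

Conversely, any Hilbert space with commuting normal unital representations of $B$ and $\bar B$ has the stated form. By covariance, $\cG_{14}^*\cU\bG_{34}^*$ commutes with $B$ and $\bar B$. So it is given by $A'$-linear unitaries as in \eqref{EqVmap}, and these define $\cV$. Cancelling $\cG$ and $\bG$ in the representation identity for $\cU$ gives (Co1). The morphisms of correspondences are the $1\otimes T\otimes1$ with $T$ an intertwiner.
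\end{proof}

\section{Type I actions of $q$-deformed compact Lie groups}

Fix $0<q<1$ and a complex simple Lie algebra $\g$. We write $\alpha_r$ for the simple roots, $\varpi_r$ for the fundamental weights, $Q\subseteq P$ for the root and weight lattices, $\varrho$ for the half sum of the positive roots, and $W$ for the Weyl group. Put $q_r=q^{(\alpha_r,\alpha_r)/2}$. For $\nu\in\R\otimes P$, let $q^\nu$ be the character $\mu\mapsto q^{(\nu,\mu)}$ of $P$.

A \emph{signature} is a character $\eps:Q\to\{\pm1\}$, and we put $\eps_r=\eps(\alpha_r)$. It determines a real form $\g_\eps$ whose compact roots are the $\beta$ with $\eps(\beta)=1$. Up to isomorphism, $\g_\eps$ depends only on the orbit $W\eps$. Fix a unitary character $\tilde\eps$ of $P$ extending $\eps$. By Steinberg's theorem, its stabilizer in $W$ is the group $W_c$ generated by the reflections in compact roots.

\subsection{Twisted enveloping algebras}

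\begin{Def}[cf.\ \cite{DC4}] For real families $\eps=(\eps_r)$ and $\eps'=(\eps'_r)$, the $^*$-algebra $U^{\eps,\eps'}$ has generators $E_r$, $F_r$ and $K_\nu$ for $\nu\in P$. They satisfy the usual relations of $U_q(\g)$, with $K_\nu E_r=q^{(\nu,\alpha_r)}E_rK_\nu$, except that
\[[E_r,F_{r'}]=\delta_{r,r'}\frac{\eps'_rK_r-\eps_rK_r^{-1}}{q_r-q_r^{-1}},\qquad K_r=K_{\alpha_r}.\]
The involution is given by $K_\nu^*=K_\nu$ and $E_r^*=F_rK_r$.
\end{Def}

The formulas
\[\Delta(K_\nu)=K_\nu\otimes K_\nu,\quad\Delta(E_r)=E_r\otimes1+K_r\otimes E_r,\quad\Delta(F_r)=F_r\otimes K_r^{-1}+1\otimes F_r\]
define coassociative $^*$-homomorphisms $U^{\eps,\eps''}\to U^{\eps,\eps'}\otimes U^{\eps',\eps''}$. The usual antipode is an anti-homomorphism $S:U^{\eps,\eps'}\to U^{\eps',\eps}$. For a signature $\eps$, the Hopf $^*$-algebra $U^{\eps,\eps}$ is $U_q(\g_\eps)$.

We write $U=U^{1,1}$ for the compact form, and $G_q$ for the associated simply connected compact quantum group. Its irreducible representations are the $V_\mu$ with $\mu\in P^+$, and their characters $\chi_\mu$ are functions on $\mathrm{Hom}(P,\C^\times)$. A module is \emph{unitary} if it is a $^*$-representation on a pre-Hilbert space.

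The algebra $U^{1,\eps}$ is a $U$-module $^*$-algebra by
\begin{equation}\label{EqAd}K_\nu\rhd b=K_\nu bK_\nu^{-1},\quad E_r\rhd b=E_rb-K_rbK_r^{-1}E_r,\quad F_r\rhd b=(F_rb-bF_r)K_r.\end{equation}
The same formulas define an action on the operators on any $U^{1,\eps}$-module. The subalgebra $\Uev$ generated by the $E_r$, $F_rK_r$ and $K_{2\nu}$ is stable under this action. For $\mu\in P^+$, put $a_\mu=K_{-2\mu}\in\Uev$.

\begin{Lem}\label{LemHC} Let $\eps$ be a signature. The module $U\rhd a_\mu$ is finite dimensional, and the invariant component $c_\mu$ of $a_\mu$ is central. Let $v$ be a vector in a $\Uev$-module, killed by all $E_r$, with $K_{-2\nu}v=s(\nu)v$ for $\nu\in P$. Then
\begin{equation}\label{EqHC}c_\mu v=\tilde\eps(\mu)\frac{\chi_\mu(t_s)}{\chi_\mu(q^{-2\varrho})}v,\qquad t_s=\tilde\eps^{-1}s\,q^{-2\varrho}.\end{equation}
The same holds for any character $\eps:Q\to\R^\times$ and any extension $\tilde\eps:P\to\C^\times$.
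\end{Lem}

\begin{proof} Choose a character $\zeta$ of $P$ with $\zeta^2=\tilde\eps$. The elements $E_r$, $\zeta(\alpha_r)^{-1}F_r$ and $\zeta(\nu)K_\nu$ identify $U^{1,\eps}$ with $U$ as a $U$-module algebra. So we may assume $\tilde\eps=1$.

Finite dimensionality is then due to Joseph and Letzter \cite{JL}, and invariant elements are central by \eqref{EqAd}. The functional $\Tr(K_{-2\varrho}\,\cdot\,)$ is invariant on $\mathrm{End}(V_\nu)$. Hence $c_\mu$ acts on $V_\nu$ by
\[\frac{\chi_\nu(q^{-2(\mu+\varrho)})}{\chi_\nu(q^{-2\varrho})}=\frac{\chi_\mu(q^{-2(\nu+\varrho)})}{\chi_\mu(q^{-2\varrho})},\]
using Weyl's character formula. These values determine the Harish-Chandra projection of $c_\mu$, which gives \eqref{EqHC}.
\end{proof}

\begin{Def} A signature $\eps$ is \emph{admissible} if $U^{1,\eps}$ has a unitary highest weight module whose highest weight $\Lambda\in\R\otimes P$ satisfies $(\Lambda+\varrho,\beta)\neq0$ for all compact roots $\beta$.
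\end{Def}

\begin{Prop}\label{PropAdm} Each real form of Hermitian type, and each $\so(2n,1)$, is given by an admissible signature.
\end{Prop}

\begin{proof} For the Hermitian case compare \cite{DC4}. Here we may take $\eps_r=-1$ for a single index $r=o$, where $\alpha_o$ has coefficient at most $1$ in each positive root. Then $W_c$ is generated by the simple reflections with $r\neq o$. We claim that any $\Lambda\in\R\varpi_o$ will do.

Replace $\eps_o$ by a real parameter $z$. Let $M_z$ be the quotient of the Verma module of highest weight $0$ by the submodule generated by the $F_rv$ with $r\neq o$. Its weight spaces do not depend on $z$, and the action and the invariant Hermitian form are polynomial in $z$. For $z=\pm q^{2(\Lambda,\alpha_o)}$, a positive rescaling of the generators turns $M_z$ into a module of highest weight $\Lambda$ over $U$, resp.\ $U^{1,\eps}$. Taking the plus sign and $\Lambda\in\N\varpi_o$, we see that the form is positive semidefinite for a sequence $z\to0$, and hence for $z=0$. By continuity, it now suffices to show that it is non-degenerate for all $z\leq0$.

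Otherwise, $M_z$ contains a non-zero vector of some weight $-\nu$, killed by all $E_r$, with $(\nu,\varpi_o)>0$. If $z<0$, then \eqref{EqHC} gives $\Lambda+\varrho-\nu\in W_c(\Lambda+\varrho)$, so $(\nu,\varpi_o)=0$, a contradiction.

For $z=0$, note that $c_{\varpi_o}=Z\rhd a_{\varpi_o}$ for an element $Z\in U$ independent of $z$. On a Verma module, both sides of \eqref{EqHC} are therefore polynomial in $z$. At $z=0$ only the highest weight of $V_{\varpi_o}$ contributes. So $c_{\varpi_o}$ acts on a module of highest weight $-\nu$ by a fixed non-zero multiple of $q^{2(\nu,\varpi_o)}$. Again $(\nu,\varpi_o)=0$.

For $\so(2n,1)$ we use $q$-oscillators, in the manner of \cite{Hay}. Let $\alpha_r=\mathbf e_r-\mathbf e_{r+1}$ for $r<n$ and $\alpha_n=\mathbf e_n$, with the $\mathbf e_r$ orthonormal, and let $\eps_r=-1$ only for $r=n$. Take an orthonormal basis $\{\delta_m\mid m\in\N^n\}$, with $\delta_m$ of weight $-\sum_r(m_r+\frac12)\mathbf e_r$. With $[k]=(q^k-q^{-k})/(q-q^{-1})$, put $b_r\delta_m=[m_r]^{1/2}\delta_{m-\mathbf e_r}$ and
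\[E_r=K_r^{1/2}b_{r+1}^*b_r\ \ (r<n),\qquad E_n=\Big(\frac{1+q}{1-q}\Big)^{1/2}K_n^{1/2}b_n,\qquad F_r=E_r^*K_r^{-1}.\]
The relations for $[E_r,F_{r'}]$ follow from
\[[l][k+1]-[k][l+1]=[l-k],\qquad[k+1]-[k]=\frac{q^{k+1/2}+q^{-k-1/2}}{q^{1/2}+q^{-1/2}}.\]
Only the multiples of $\delta_0$ are killed by all $E_r$. As the Serre elements in the $F_r$ commute with the $E_r$, they vanish by induction on the weight. Those in the $E_r$ vanish by taking adjoints. So we have a unitary highest weight module. Here $\Lambda+\varrho=(n-1,\dots,1,0)$, which is orthogonal to no compact root $\pm\mathbf e_r\pm\mathbf e_{r'}$.
\end{proof}

\subsection{The ergodic action}

\begin{Theorem}\label{TheoAct} Let $\eps\neq1$ be admissible. Put $X=W/W_c$, and $\eps_x=w\eps$ for $x=wW_c$. Then $G_q$ acts ergodically on a von Neumann algebra $B=\bigoplus_{x\in X}B(H_x)$ with the following properties.
\begin{enumerate}
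\item[(B1)] $H_x$ is the completion of an infinite dimensional unitary highest weight module $H_x^0$ over $U^{1,\eps_x}$.
\item[(B2)] The algebra $\sB$ of $G_q$-finite elements preserves each $H_x^0$, and $U$ acts on it by \eqref{EqAd}.
\item[(B3)] On each $H_x$, the density $D$ is a positive multiple of $K_{-2\varrho}$.
\end{enumerate}
\end{Theorem}

\begin{proof} \emph{Step 1: the action.} Let $\mathscr{R}\subseteq\Uev$ be the $^*$-algebra generated by the $U\rhd a_\mu$. Let $\sB$ be its image in a unitary module of highest weight $\Lambda$, as provided by admissibility. As $\sB$ is locally finite, it carries a coaction $\alpha$ of the Hopf $^*$-algebra of $G_q$, with $Z\rhd b=(\id\otimes Z)\alpha(b)$. Invariant elements commute with $U^{1,\eps}$, so they are scalars. Thus $\varphi=(\id\otimes h)\alpha$ is scalar valued.

For $b$ in the isotypic component $\sB_\mu$, write $\alpha(b)=\sum b_{jk}\otimes u_{jk}$, using an orthonormal weight basis of $V_\mu$. The orthogonality relations give
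\[\varphi(b^*b)1=\sum_{j,k} h(u_{jk}^*u_{jk})\,b_{jk}^*b_{jk},\qquad h(u_{jk}^*u_{jk})\geq(\dim_qV_\mu)^{-2}.\]
Since $b=\sum_jb_{jj}$, we obtain in any $^*$-representation
\begin{equation}\label{EqBound}\|b\|\leq(\dim_qV_\mu)^2\varphi(b^*b)^{1/2}.\end{equation}
So $\varphi$ is a faithful state with a bounded GNS representation. The coaction extends to an ergodic action on the generated von Neumann algebra $B$. The state $\varphi$ is faithful on $B$, and the spectral subspaces of $B$ are the finite dimensional spaces $\sB_\mu$, see \cite{Boc}.

\emph{Step 2: the modular group.} Consider the set of $b\in\sB$ with $\varphi(bc)=\varphi(c(K_{-2\varrho}\rhd b))$ for all $c\in\sB$. It is a subalgebra. It contains the $a_\mu$, since these commute with the elements of weight zero. It is stable under $U$, since
\[\varphi((Z\rhd b)c)=\varphi(b(S(Z)\rhd c)),\qquad S^2(Z)=K_{-2\varrho}ZK_{2\varrho}.\]
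So it is all of $\sB$, and $\sigma_t^\varphi$ is the action of the torus element $K_{-2\varrho}^{it}$.

\emph{Step 3: the joint spectrum of the $a_\mu$.} Put $t=\tilde\eps^{-1}q^{-2(\Lambda+\varrho)}$. By admissibility, $t(\beta)\neq1$ for every root $\beta$. For $w\in W$, write $w\cdot\Lambda=w(\Lambda+\varrho)-\varrho$ and
\[s_w=\tilde\eps\,(wt)\,q^{2\varrho}=\eta_wq^{-2w\cdot\Lambda},\qquad\eta_w=\tilde\eps/w\tilde\eps.\]
The character $\eta_w$ of $P$ takes values in $\{\pm1\}$, and $\eta_w=\eta_{w'}$ if and only if $wW_c=w'W_c$.

The number $\varphi(a_\mu)$ is the value of $c_\mu$, which is given by \eqref{EqHC} with $t_s=t$. Apply Weyl's formula to $\chi_\mu(t)$, and expand the inverse of
\[\chi_\mu(q^{-2\varrho})=\mathrm{const}\cdot q^{-2(\mu+\varrho,\varrho)}\prod_{\beta>0}(1-q^{2(\mu+\varrho,\beta)})\]
in geometric series. With $\mathcal P$ Kostant's partition function and $C\neq0$ independent of $\mu$, this gives
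\begin{equation}\label{EqMoments}\varphi(a_\mu)=C\sum_{w\in W}\sum_{\nu\in Q^+}\sgn(w)\,\mathcal P(\nu)\,(s_wq^{2\nu})(\mu+\varrho).\end{equation}
The left hand sides are the moments of the joint spectral measure of the commuting bounded self-adjoint operators $a_{\varpi_r}$. The right hand sides are the moments of a finite, compactly supported, atomic measure. So these two measures are equal. As $\varphi$ is faithful, $L^2(B)$ is the direct sum of joint eigenspaces of the $a_\mu$, with eigenvalues among the characters $s_wq^{2\nu}$. In particular, none of the $a_\mu$ has a kernel.

\emph{Step 4: decomposition.} An element of weight $\beta$ multiplies joint eigenvalues by $q^{-2\beta}$. So $\mathscr R$ preserves the algebraic sum $\mathcal D$ of the eigenspaces, on which the $a_\mu$ are invertible. Now $E_r\rhd a_{\varpi_r}$ and $F_r\rhd a_{\varpi_r}$ are non-zero multiples of $E_ra_{\varpi_r}$ and $F_rK_ra_{\varpi_r}$. Hence $\Uev$ is the localization of $\mathscr R$ at the $a_\mu$, and it acts on $\mathcal D$. This action preserves the sign of a joint eigenvalue.

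On the part of $\mathcal D$ with sign $\eta_w$, define
\[\tilde K_\nu=|K_{-2\nu}|^{-1/2},\qquad\tilde F_r=(F_rK_r)\tilde K_r^{-1}.\]
Then $K_{2\alpha_r}=\eta_w(\alpha_r)\tilde K_r^2$, and $\eps\eta_w=w\eps$ on $Q$. It follows that $E_r,\tilde F_r,\tilde K_\nu$ define a $^*$-representation of $U^{1,w\eps}$. On $\Uev$, the formulas \eqref{EqAd} involve only $E_r$, $F_rK_r$ and the weight grading, so they remain valid with the new generators.

By Step 3, the weights of $\mathcal D$ are bounded above. So each non-zero closed $B$-invariant subspace contains a joint eigenvector killed by all $E_r$. This vector generates a unitary highest weight module, whose closure is irreducible under $\sB$ and is determined by the eigenvalue $s$. As the $c_\mu$ are scalars in $\sB$, formula \eqref{EqHC} gives $t_s\in Wt$, that is, $s=s_w$ for some $w$. We conclude that
\[B=\bigoplus_{w\in Y}B(H_w)\]
for a subset $Y\subseteq W$, where $H_w^0$ is a unitary $U^{1,w\eps}$-module of highest weight $w\cdot\Lambda$. Property (B2) holds by the above. By Step 2, $D=\kappa_wK_{-2\varrho}$ on $H_w$ for some $\kappa_w>0$.

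\emph{Step 5: $Y$ meets each coset $x$ exactly once.} Let $M(\nu)$ denote a Verma module. Comparing the atoms of the two measures in Step 3 gives an identity of formal characters,
\begin{equation}\label{EqChar}\sum_{w\in Y\cap x}\kappa_w\ch H_w^0=C_x\sum_{w\in x}\sgn(w)\ch M(w\cdot\Lambda),\qquad C_x\neq0.\end{equation}
The points $w(\Lambda+\varrho)$ with $w\in x$ form a free orbit of a conjugate of $W_c$. So the right hand side is non-zero, and $Y\cap x\neq\emptyset$.

Fix $w_1\in Y\cap x$. By \eqref{EqHC}, all composition factors of the Verma modules $M(w\cdot\Lambda)$ with $w\in x$ have highest weights of this same form. Hence
\[\ch H_{w_1}^0=\sum_{w\in x}n_w\ch M(w\cdot\Lambda)\]
for certain integers $n_w$. Let $N$ be the number of positive compact roots. Evaluate the characters at $u\xi$, with $\xi$ strictly dominant and $u\downarrow0$. The alternating sum $\sum_{w\in x}\sgn(w)e^{u(w(\Lambda+\varrho),\xi)}$ is $O(u^N)$. By positivity of the terms on the left of \eqref{EqChar}, so is $\sum_{w\in x}n_we^{u(w(\Lambda+\varrho),\xi)}$.

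Hence $\sum_wn_wf(w(\Lambda+\varrho))=0$ for all polynomials $f$ of degree less than $N$. These polynomials restrict to a hyperplane in the functions on a free orbit, since the coinvariant algebra of $W_c$ is one-dimensional in its top degree $N$. So $n_w$ is proportional to $\sgn(w)$. All the $H_w^0$ with $w\in Y\cap x$ thus have proportional characters, hence the same highest weight, and $|Y\cap x|=1$.

Finally, the alternating sum vanishes to order exactly $N$. As $\eps\neq1$, this is less than the number of positive roots, so $H^0_{w_1}$ is infinite dimensional.
\end{proof}

\begin{Cor}\label{CorFactor} For $\g_\eps=\so(2n,1)$, the quantum group $G_q$ acts ergodically on a type I factor in such a way that (B1)--(B3) hold with $X=\{x\}$ and $\eps_x=\eps$.
\end{Cor}

\begin{proof} Use the module from the proof of Proposition \ref{PropAdm}. The group $W_c$ has index two, and the reflection in $\mathbf e_n$ lies outside it and fixes both $\eps$ and $\Lambda+\varrho$. By \eqref{EqChar}, the two $H_x^0$ are isomorphic $U^{1,\eps}$-modules. The two signs $\eta_w$ are trivial on $Q$. So the subalgebra generated by the $U\rhd a_\mu$ with $\mu\in P^+\cap Q$ acts in the same way on both $H_x$. It acts irreducibly, as it contains the elements $a_{2\varpi_r}$, $E_ra_{2\varpi_r}$ and $F_rK_ra_{2\varpi_r}$. Its weak closure is the required invariant subfactor.
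\end{proof}

The modular group of $h$ is given by simultaneous left and right translation by $K_{-2\varrho}^{it}$. Hence (B2) and (B3) imply \eqref{EqMod}, and Section \ref{SecGen} applies to both of these actions.

\section{Quantized non-compact real forms}

Fix an action as in Theorem \ref{TheoAct} or Corollary \ref{CorFactor}, and let $\HH$ be given by Theorem \ref{TheoRefl}. Write $U^{xy}=U^{\eps_x,\eps_y}$. Each $U^{xx}$ is then a quantized enveloping Hopf $^*$-algebra of $\g_\eps$.

\begin{Theorem}\label{TheoMain} Let $0<q<1$, and let $\eps\neq1$ be an admissible signature, for example one of Hermitian type. Then $\HH$ is a partial locally compact quantum group with object set $W/W_c$. For $\g_\eps=\so(2n,1)$ and the action of Corollary \ref{CorFactor}, it is a unimodular locally compact quantum group. In both cases $\phi(\Unit_{xy})=\infty$, and the following hold.
\begin{enumerate}[(1)]
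\item For each unitary representation $(\cE,\cV)$ of $\HH$, there are canonical dense subspaces $\cE^0_{xy}\subseteq\cE_{xy}$ carrying $^*$-representations of $U^{xy}$. Intertwiners restrict to module maps.
\item If $\cE''$ is the tensor product of $\cE$ and $\cE'$, then $\cE^0_{xy}\otimes\cE'^0_{yz}$ is a submodule of $\cE''^0_{xz}$, on which $U^{xz}$ acts through $\Delta:U^{xz}\to U^{xy}\otimes U^{yz}$.
\item There is a unitary representation of $\HH$ in which all $U^{xy}$ act faithfully.
\end{enumerate}
\end{Theorem}

We first introduce smooth vectors. Call a vector $\zeta$ in a unitary representation $\cK$ of $G_q$ \emph{smooth} if its isotypic components satisfy $\|\zeta_\mu\|=O(\gamma^{-|\mu|})$ for all $\gamma>1$. The norm of an element of $U$ on $V_\mu$ grows at most exponentially in $|\mu|$. On the other hand, by Lemma \ref{LemHC}, the central element $\sum_rc_{\varpi_r}$ of $U$ does grow exponentially. So $\zeta$ is smooth if and only if $\sum_\mu\|Z\zeta_\mu\|^2<\infty$ for all $Z\in U$. The space $\cK^\infty$ of smooth vectors is a unitary $U$-module.

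Call an equivariant bilinear map on $G_q$-finite vectors \emph{tame} if its norm on the $(\mu,\nu)$-component is $O(C^{|\mu|+|\nu|})$ for some $C$. The highest weights occurring in $V_\mu\otimes V_\nu$ have norm at most $|\mu|+|\nu|$. Hence a tame map extends to a $U$-linear map on the algebraic tensor product of the spaces of smooth vectors, with smooth values.

Let $H_x^{0*}$ be the restricted dual of $H_x^0$, which is a $U^{\eps_x,1}$-module by means of $S$. Let
\[\cF=\bigoplus_xH_x^0\otimes H_x^{0*}\subseteq B\]
be the algebra of finite matrices. The action of $U$ on $\cF$ through $\Delta$ is the action \eqref{EqAd}. We embed $H_x^{0*}$ in $\bar H_x$ by $(\xi\otimes\omega)\Omega=\xi\otimes\omega$.

\begin{Lem}\label{LemSmooth} Let $\cK$ be an equivariant correspondence. Then $\cK^\infty$ is an $\cF$-bimodule, and both multiplication maps are $U$-linear.
\end{Lem}

\begin{proof} By (B3), the functional $\varphi$ is invariant on $\cF$ for the action \eqref{EqAd}. By (B2), $\sB\cF\subseteq\cF$. It follows that
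\[\langle b\Omega,(Z\rhd f)\Omega\rangle=\langle(Z^*\rhd b)\Omega,f\Omega\rangle,\qquad b\in\sB,\ f\in\cF,\ Z\in U.\]
So if $f_\mu\in\sB_\mu$ are the isotypic components of $f$, those of $Z\rhd f$ are the $Z\rhd f_\mu$. Thus $f\mapsto f\Omega$ is a $U$-linear map into $L^2(B)^\infty$. By \eqref{EqBound}, $\sum f_\mu$ converges in norm to $f$.

The left multiplication of $\sB$ on $\cK$ is equivariant, and it is tame by \eqref{EqBound}. For $b\in\sB$, let $r(b)\in\bar B$ be right multiplication by $b$ on $L^2(B)$. Writing $\alpha(b)=\sum b_{(0)}\otimes b_{(1)}$, the definition of $\cU_B$ gives
\[r(b)\otimes1=\sum\bar\alpha(r(b_{(0)}))(1\otimes b_{(1)}).\]
This identity in $\bar B\otimes A$ shows that $\zeta\otimes b\mapsto r(b)\zeta$ is equivariant on any $\cK$. It is tame, since $\|r(b)\|=\|K_{\varrho}\rhd b\|$ by Step 2 above. Both multiplications therefore extend to smooth vectors.
\end{proof}

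Let $\cK$ correspond to $(\cE,\cV)$ under Proposition \ref{PropEquiv}. As $\cK^0=\cF\cK^\infty\cF$ is a dense non-degenerate $\cF$-bimodule, there are unique dense subspaces $\cE^0_{xy}\subseteq\cE_{xy}$ with
\begin{equation}\label{EqDec}\cK^0=\bigoplus_{x,y}H_x^0\otimes\cE^0_{xy}\otimes H_y^{0*}.\end{equation}

\begin{Lem}\label{LemDec} There are unique $U^{xy}$-module structures on the $\cE^0_{xy}$ such that $U$ acts on \eqref{EqDec} through $\Delta^{(2)}:U\to U^{1,\eps_x}\otimes U^{xy}\otimes U^{\eps_y,1}$. They are unitary.
\end{Lem}

\begin{proof} The algebra $U^{xy}$ acts on $H_x^{0*}\otimes\cK^0\otimes H_y^0$ through $\Delta^{(2)}$. The actions of $\cF$ on $H_x^{0*}$, $H_y^0$ and $\cK^0$ are module maps, the last by Lemma \ref{LemSmooth}. So the action of $U^{xy}$ descends to
\[H_x^{0*}\otimes_\cF\cK^0\otimes_\cF H_y^0\cong\cE^0_{xy}.\]
It has the required property by coassociativity, since $\cF\otimes_\cF\cK^0\otimes_\cF\cF\cong\cK^0$ as $U$-modules.

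The formulas
\begin{equation}\label{EqGen}\Delta^{(2)}(K_\nu)=K_\nu\otimes K_\nu\otimes K_\nu,\quad\Delta^{(2)}(E_r)=E_r\otimes1\otimes1+K_r\otimes E_r\otimes1+K_r\otimes K_r\otimes E_r,\end{equation}
and their analogue for $F_r$, can be solved for the middle leg. This gives uniqueness. As $H_y^0$ and $\cF\Omega$ are unitary modules, the two-legged version of these formulas shows that $H_y^{0*}$ is unitary. As $\cK^0$ is unitary, \eqref{EqGen} then shows that $\cE^0_{xy}$ is unitary.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{TheoMain})] The assertions preceding (1) follow from Theorem \ref{TheoRefl}, since $D$ is bounded and the $H_x$ are infinite dimensional. Part (1) is Lemma \ref{LemDec}, whose construction is functorial.

For (2), let $\cK,\cK',\cK''$ be the associated correspondences. Take $\zeta'\in\cK'$ of type $\mu$, and let $\Omega_h\in L^2$ be the cyclic vector. Then
\[\cU'(\zeta'\otimes\Omega_h)=\sum_{j,k}\zeta'_{jk}\otimes u_{jk}\Omega_h,\qquad\|\zeta'_{jk}\|\leq\|\zeta'\|,\]
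and $u_{jk}\Omega_h=u'_{jk}\Omega_h$ with $u'_{jk}\in A'$ of norm at most $\dim_qV_\mu$. Since $(\id\otimes h)\alpha=\varphi$, we find for $b\in B$ that
\[\|b\zeta'\|=\|\alpha(b)\cU'(\zeta'\otimes\Omega_h)\|\leq(\dim_qV_\mu)^3\|\zeta'\|\,\|b\Omega\|.\]
So $b\Omega\mapsto b\zeta'$ is a bounded $B$-linear map $L^2(B)\to\cK'$. It has the form $1\otimes R_{\zeta'}$, where $R_{\zeta'}$ maps $\bar H_y$ into $\bigoplus_z\cE'_{yz}\otimes\bar H_z$. Define
\[\zeta\boxtimes\zeta'=(1\otimes1\otimes R_{\zeta'})\zeta\in\cK'',\qquad\zeta\in\cK.\]
The covariance of the left action on $\cK'$ gives, after cancelling $\cG$,
\[\cV'\bG(R_{\zeta'}\otimes1)=\sum(R_{\zeta'_{(0)}}\otimes1)\bG(1\otimes\zeta'_{(1)}).\]
Multiplying on the left by $\cG\cV$, we see that $\boxtimes$ is equivariant. It is tame by the above estimate, so it extends to a $U$-linear map on smooth vectors. On $\cK^0\otimes\cK'^0$, this map is
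\[(\xi\otimes e\otimes\omega)\boxtimes(\xi'\otimes e'\otimes\omega')=\omega(\xi')\,\xi\otimes e\otimes e'\otimes\omega'.\]
The evaluation $H_y^{0*}\otimes H_y^0\to\C$ is $U^{yy}$-linear. Hence $H_x^0\otimes\cE^0_{xy}\otimes\cE'^0_{yz}\otimes H_z^{0*}$ lies in $\cK''^0$, and $U$ acts on it through the iterated comultiplication. Solving \eqref{EqGen} for the middle leg gives (2).

For (3), take $\cK=\bigoplus_\mu L^2(B)\otimes V_\mu\otimes L^2(B)$ with the diagonal representation of $G_q$. Let $B$ act on the first leg and $\bar B$ on the last. This is an equivariant correspondence, and $\cK^0$ contains the $U$-modules $\cF\otimes V_\mu\otimes\cF$. So $\cE^0_{xy}$ contains each of the $U^{xy}$-modules $H_x^{0*}\otimes V_\mu\otimes H_y^0$.

Suppose $Z\in U^{xy}$ acts as zero on all of these. Apply to the outer legs of $\Delta^{(2)}(Z)$ the vector states of the lowest and highest weight vectors. The resulting element $\Theta(Z)\in U$ vanishes on all $V_\mu$, so it is zero. But $U^{xy}$ and $U$ have the same triangular decomposition. In it, $\Theta$ sends each monomial to a non-zero multiple of itself, plus terms of lower degree in the $E_r$ and $F_r$. So $\Theta$ is injective, and $Z=0$.
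\end{proof}

\begin{Rems}\label{RemsEnd}
\begin{enumerate}
\item The algebra $M$ is Morita equivalent to $L^\infty(G_q)$, and each $\Unit_{xy}$ has central support $1$. Indeed, the largest central projection $z\in A$ with $\alpha(p_y)(p_x\otimes z)=0$ is invariant under right translation by the maximal torus. This torus acts ergodically on the centre of $A$ \cite{Tom}, so $z=0$. Thus for $|X|>1$ the object set is not central, just as in \cite{DC5}, and $\HH$ does not split into quantum groups and torsors. For $\mathfrak{su}(m,n)$ there are $\binom{m+n}{m}$ objects.

\item For $\g=\mathfrak{sl}_2$, Corollary \ref{CorFactor} gives the quantum projective plane, and $\HH$ is by \cite{DC2} the quantum group of \cite{KK}. Theorem \ref{TheoAct} gives the Podle\'s spheres. The partial compact quantum groups attached to these by \cite{DCY,DCT} are the dynamical quantum $SU(2)$ groups, whose function algebras have the equivariant correspondences as their representations. Proposition \ref{PropEquiv} thus accounts for the appearance of a non-compact real form in \cite{DC5}.

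\item We do not claim that a representation of $\HH$ is determined by its differential. Already for the group of \cite{KK}, the enveloping algebra has to be supplemented by further generators \cite{GKK}. We have also not described the coordinate functions affiliated with $M$.

\item We have verified admissibility only in the cases of Proposition \ref{PropAdm}. We expect it for all real forms with a compact Cartan subalgebra, for instance by means of the universal $K$-matrices of \cite{DCM}. We do not know whether the higher rank Hermitian forms also admit a quantization with a single object.
\end{enumerate}
\end{Rems}

\begin{thebibliography}{99}
\bibitem{Boc} F. Boca, Ergodic actions of compact matrix pseudogroups on C$^*$-algebras, \emph{Ast\'erisque} 232 (1995).
\bibitem{Con} A. Connes, On the spatial theory of von Neumann algebras, \emph{J. Funct. Anal.} 35 (1980).
\bibitem{DC1} K. De Commer, Galois objects and cocycle twisting for locally compact quantum groups, \emph{J. Operator Theory} 66 (2011).
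\bibitem{DC2} K. De Commer, On a correspondence between $SU_q(2)$, $\widetilde E_q(2)$ and $\widetilde{SU}_q(1,1)$, \emph{Comm. Math. Phys.} 304 (2011).
\bibitem{DC3} K. De Commer, On projective representations for compact quantum groups, \emph{J. Funct. Anal.} 260 (2011).
\bibitem{DC4} K. De Commer, Representation theory of quantized enveloping algebras with interpolating real structure, \emph{SIGMA} 9 (2013).
\bibitem{DC5} K. De Commer, C$^*$-algebraic partial compact quantum groups, \emph{J. Funct. Anal.} 270 (2016).
\bibitem{DCDR} K. De Commer and J. De Ro, Approximation properties for dynamical W$^*$-correspondences, \emph{Adv. Math.} (2024).
\bibitem{DCDT} K. De Commer and J. R. Dzokou Talla, Quantum $SL(2,\R)$ and its irreducible representations, \emph{J. Operator Theory} (2024).
\bibitem{DCM} K. De Commer and M. Matassa, Quantum flag manifolds, quantum symmetric spaces and their associated universal $K$-matrices, \emph{Adv. Math.} 366 (2020).
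\bibitem{DCMo} K. De Commer and S. T. Moore, Representation theory of the reflection equation algebra I: A quantization of Sylvester's law of inertia, preprint (2024).
\bibitem{DCT} K. De Commer and T. Timmermann, Partial compact quantum groups, arXiv:1409.1685.
\bibitem{DCY} K. De Commer and M. Yamashita, Tannaka--Kre\u{\i}n duality for compact quantum homogeneous spaces. I. General theory, arXiv:1211.6552.
\bibitem{En1} M. Enock, Measured quantum groupoids in action, \emph{M\'em. Soc. Math. Fr.} 114 (2008).
\bibitem{En2} M. Enock, Morita equivalence of measured quantum groupoids. Application to deformation of measured quantum groupoids by 2-cocycles, \emph{Banach Center Publ.} 98 (2012).
\bibitem{GKK} W. Groenevelt, E. Koelink and J. Kustermans, The dual quantum group for the quantum group analog of the normalizer of $SU(1,1)$ in $SL(2,\C)$, \emph{Int. Math. Res. Not.} (2010).
\bibitem{Hay} T. Hayashi, $q$-analogues of Clifford and Weyl algebras, \emph{Comm. Math. Phys.} 127 (1990).
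\bibitem{JL} A. Joseph and G. Letzter, Local finiteness of the adjoint action for quantized enveloping algebras, \emph{J. Algebra} 153 (1992).
\bibitem{KK} E. Koelink and J. Kustermans, A locally compact quantum group analogue of the normalizer of $SU(1,1)$ in $SL(2,\C)$, \emph{Comm. Math. Phys.} 233 (2003).
\bibitem{Kor} L. I. Korogodsky, Quantum group $SU(1,1)\rtimes\mathbb{Z}_2$ and super-tensor products, \emph{Comm. Math. Phys.} 163 (1994).
\bibitem{KV} J. Kustermans and S. Vaes, Locally compact quantum groups in the von Neumann algebraic setting, \emph{Math. Scand.} 92 (2003).
\bibitem{Les} F. Lesieur, Measured quantum groupoids, \emph{M\'em. Soc. Math. Fr.} 109 (2007).
\bibitem{PW} P. Podle\'s and S. L. Woronowicz, Quantum deformation of Lorentz group, \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{Tom} R. Tomatsu, Product type actions of $G_q$, \emph{Adv. Math.} 269 (2015).
\bibitem{Vak} L. L. Vaksman, \emph{Quantum bounded symmetric domains}, Amer. Math. Soc. (2010).
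\bibitem{Wor} S. L. Woronowicz, Unbounded elements affiliated with C$^*$-algebras and non-compact quantum groups, \emph{Comm. Math. Phys.} 136 (1991).
\end{thebibliography}

\end{document}
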